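\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\Scal}{\mathsf{Scal}}
\newcommand{\Hess}{\mathsf{Hess}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\de}{\,\mathrm{d}}

\title[A cone theorem in the collapsed case]{A cone theorem for collapsed spaces with Ricci curvature bounded below and applications}
\author{Claude}
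\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the cone theorem of Cheeger and Colding from Euclidean volume growth to every order of growth. Suppose that, in a manifold with non-negative Ricci curvature, all balls of radius $r\geq1$ have volume at most $Ar^k$, and that this order is attained at one point. Then $k$ is an integer and every asymptotic cone is a metric cone. Likewise, in a possibly collapsed Ricci limit space of essential dimension $k$, every tangent cone at a point of positive upper $k$-density is a metric cone. The applications concern
\begin{itemize}
\item manifolds in which balls of equal radius have comparable volume,
\item the structure at infinity and the first Betti number of manifolds with $\Ric\geq0$ and $\Scal\geq1$, in all dimensions.
\end{itemize}
In place of the Bishop--Gromov inequality we use a new almost monotone quantity whose definition does not involve the dimension. It compares the heat kernel entropy at the scales $R$ and $\sqrt R$.
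\end{abstract}

\maketitle

\section{Introduction}

A fundamental theorem of Cheeger and Colding \cite{CC0} describes a manifold with non-negative Ricci curvature whose volume grows as fast as possible: each of its blow-downs is a metric cone. The local version of this fact underlies the regularity theory of non-collapsed Ricci limit spaces. At the other extreme, Sormani \cite{Sor1} showed that if the volume grows linearly, then each blow-down is a line or a half line. Between the two extremes, blow-downs can be far from conical \cite{PW}.

Manifolds in this paper are complete, connected and without boundary. We write $V(x,r):=\Vol(B_r(x))$, and $H_t(x,y)$ for the heat kernel. A \emph{Ricci limit space} $(\X,\sd,\m)$ is a pointed measured Gromov--Hausdorff limit of $n$-manifolds $(M_i,g_i,p_i)$ with a uniform lower Ricci bound, equipped with the measures $\Vol/V(p_i,1)$. Its \emph{essential dimension} is the integer $k$ such that the tangent cone is $\R^k$ at $\m$-almost every point \cite{CN}. An \emph{asymptotic cone} of $M$ is a limit of $(M,r_i^{-2}g,p)$ with $r_i\to\infty$. A pointed space is called a metric cone only if its base point is a vertex. An $\RCD(0,k)$ space is \emph{non-collapsed} if its measure is a constant multiple of the Hausdorff measure $\mathcal H^k$.

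\begin{thm*}[\cite{CC0,CC}]
If $(M^n,g)$ has $\Ric\geq0$ and $\lim_{r\to\infty}r^{-n}V(p,r)>0$, then every asymptotic cone of $M$ is a metric cone. Every tangent cone of a non-collapsed Ricci limit space is a metric cone.
\end{thm*}

Positive scalar curvature leads to the intermediate growth rates, where this theorem says nothing. Cucinotta and Mondino \cite{CM} proved splitting and first Betti number rigidity results for a class of $4$-manifolds with $\Ric\geq0$ and $\Scal\geq1$. They pointed to Gromov's volume growth conjecture as the main problem about these curvature conditions. The conjecture has since been proved by Antonelli \cite{Ant}, Ge \cite{Ge} and Kong--Zhu \cite{KZ}:
\begin{equation}\label{E|Gromov}
\Ric\geq0,\ \ \Scal\geq1\quad\Longrightarrow\quad V(x,r)\leq C(n)r^{n-2}\ \text{ for all }x\in M,\ r>0.
\end{equation}
This is a counterpart of Bishop's inequality, and one would like a counterpart of the Cheeger--Colding theorem to go with it. Our first theorem provides one, for any exponent and with no assumption on the scalar curvature.

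\begin{thm}\label{T1}
Let $(M^n,g)$ have $\Ric\geq0$, let $p\in M$, and let $k>0$ be a real number. Assume that
\begin{equation}\label{E|hyp}
\sup_{x\in M,\ r\geq1}\frac{V(x,r)}{r^k}<\infty
\qquad\text{and}\qquad
\limsup_{r\to\infty}\frac{V(p,r)}{r^k}>0.
\end{equation}
Then $k$ is an integer and every asymptotic cone of $M$ is a metric cone. An asymptotic cone obtained along radii $r_i$ with $\inf_i r_i^{-k}V(p,r_i)>0$ is a non-collapsed $\RCD(0,k)$ space.
\end{thm}

For $k=n$ the first condition in \eqref{E|hyp} is Bishop's inequality, and we recover the Cheeger--Colding theorem. For $k=1$ both conditions follow from linear volume growth, by the Calabi--Yau estimate, and we recover Sormani's description of the blow-downs.

The second theorem is the local version. It applies to every Ricci limit space.

\begin{thm}\label{T2}
Let $(\X,\sd,\m)$ be a Ricci limit space of essential dimension $k\geq1$. Then $r^{-k}\m(B_r(x))$ is bounded for $r\leq1$ and $x$ in any bounded set. If $p\in\X$ satisfies
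\[
\limsup_{r\to0}\frac{\m(B_r(p))}{r^k}>0,
\]
then every tangent cone at $p$ is a metric cone. A tangent cone obtained along radii $r_i$ with $\inf_i r_i^{-k}\m(B_{r_i}(p))>0$ is a non-collapsed $\RCD(0,k)$ space.
\end{thm}

Hence non-conical tangent cones, such as those of Menguy \cite{Men} and Pan--Wei \cite{PW}, occur only where the $k$-dimensional density vanishes.

Both theorems come from the following comparison between three radii, once its remainder term is identified (Lemma \ref{L|mono}). The dimension enters only through the constant.

\begin{thm}\label{T3}
Let $(M^n,g)$ have $\Ric\geq-K$, with $K\geq0$. If $p\in M$, $0<r\leq R$ and $KR^2\leq1$, then
\[
V(p,r)\,V(p,R)\leq C(n)\exp\Big(2\int_M\log V(x,\sqrt{rR})\,H_{R^2}(p,x)\de\Vol(x)\Big).
\]
In particular, $V(p,r)V(p,R)\leq C(n)\sup_xV(x,\sqrt{rR})^2$.
\end{thm}

\begin{remark}[On the assumptions of Theorem \ref{T1}]
It is not enough to assume $V(p,r)\asymp r^k$ at one point. A paraboloid has $k=3/2$. The product of two paraboloids has $k=3$ and a two-dimensional asymptotic cone. See \cite{Ye} for results relating the growth at one point to the dimension of asymptotic cones.
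\end{remark}

\begin{remark}[On the volume ratio]
The proof of Cheeger and Colding starts from the convergence of $r^{-n}V(p,r)$. Under \eqref{E|hyp}, the ratio $r^{-k}V(p,r)$ need not converge, and different asymptotic cones can have cross sections of different volume. This happens even for metrics bi-Lipschitz to $\R^k\times S^2$; see Section \ref{S5}.
\end{remark}

\begin{remark}[On related uses of entropy]
Ni's entropy formula \cite{Ni}, like the Bishop--Gromov inequality, is tied to the dimension $n$. The dependence of the entropy on the pole of the heat kernel was exploited by Bamler \cite{Bam}, and by Ge \cite{Ge} in his proof of \eqref{E|Gromov}. Kong and Zhu \cite{KZ} use the deficit in the Bakry--\'Emery estimate to detect splitting directions. We use the same deficit to detect cones, through a Riemannian form of the Blachman--Stam inequality \cite{Sta,Bla}.
\end{remark}

We turn to the applications. The first one assumes no particular growth rate.

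\begin{corollary}\label{C1}
Let $(M^n,g)$ be non-compact with $\Ric\geq0$. Assume that $V(x,r)\leq A\,V(y,r)$ for some $A$, all $x,y\in M$ and all $r\geq1$. Then there is an integer $k$ such that $V(x,r)\asymp r^k$ for $r\geq1$. Every asymptotic cone of $M$ is a non-collapsed $\RCD(0,k)$ metric cone.
\end{corollary}

The second one extends Li's heat kernel asymptotics \cite{Li} from the case $k=n$. It also gives a class of manifolds on which Milnor's finite generation conjecture holds. We denote by $\omega_k$ the volume of the unit ball of $\R^k$.

\begin{corollary}\label{C2}
Under the assumptions of Theorem \ref{T1}, $\pi_1(M)$ is finitely generated. If moreover $\liminf_{r\to\infty}r^{-k}V(p,r)>0$, then, for all $a>0$ and $x,y\in M$,
\[
\lim_{r\to\infty}\frac{V(p,ar)}{V(p,r)}=a^k,\qquad
\lim_{t\to\infty}V(p,\sqrt t)\,H_t(x,y)=\frac{\omega_k}{(4\pi)^{k/2}}.
\]
\end{corollary}

The last one concerns scalar curvature. If $\Ric\geq0$, $\Scal\geq1$ and $b_1(M)=b$, then \eqref{E|Gromov} and Anderson's covering argument \cite{And} give $V(p,r)\leq Cr^{n-2-b}$ for $r\geq1$. We describe the manifolds that attain this order.

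\begin{corollary}\label{C3}
Let $(M^n,g)$, $n\geq3$, be non-compact with $\Ric\geq0$ and $\Scal\geq1$.
\begin{enumerate}
\item Either $V(p,r)=o(r^{n-2})$, or every asymptotic cone of $M$ is a metric cone.
\item Let $b=b_1(M)$ and assume that $\liminf_{r\to\infty}r^{-(n-2-b)}V(p,r)>0$. Then every asymptotic cone of the universal covering is a non-collapsed $\RCD(0,n-2)$ metric cone which splits off $\R^b$.
\end{enumerate}
\end{corollary}

\begin{remark}[On a related result by Cucinotta--Mondino]
When $b=n-3$, the growth assumption in (2) is automatic, and the universal covering itself splits off $\R^b$. This was proved in \cite{CM} for $n=4$ under additional hypotheses. The general case follows from \eqref{E|Gromov}, as explained in \cite[Section 1]{Ant}. When $1\leq b\leq n-5$, the splitting at infinity in (2) cannot be improved to a splitting of $\R^b$ in the covering; see Section \ref{S5}.
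\end{remark}

Here is the idea of the proofs. Set $\ell_t:=-\log H_t(p,\cdot)$. On a cone with vertex $p$ one has $\Hess\,\ell_t=g/2t$. On a collapsed manifold this can hold only in the directions that survive in the limit, and there is no smooth distribution of such directions to work with. We let a second heat kernel, of a much shorter time $T$, select them. Thus we consider the functions
\[
F_x=\Big(1+\frac Tt\Big)\ell_{t+T}+\frac Tt\log H_T(x,\cdot),
\]
which are affine in Euclidean space. The Bakry--\'Emery estimate for $F_x$, averaged in $x$, is an inequality between derivatives of entropies. Along the curves $T=r\sqrt t$ these combine into a total derivative, up to a term with bounded integral. This proves Theorem \ref{T3}. Under \eqref{E|hyp} it also shows that the Bakry--\'Emery deficit is integrable over all scales. Since $T/t\to0$, the vanishing of the deficit gives $\Hess\,\ell_t=g/2t$ on each asymptotic cone, and the conclusion follows from this identity.

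\section{Preliminary lemmas}

In the first three lemmas, $(M^n,g,p)$ has $\Ric\geq-K$ with $K\geq0$, and $P_t$ is its heat semigroup. Unless stated otherwise, $C$ depends only on $n$. For $Kt\leq4$ and $d=\sd(x,y)$, we have \cite{LY,Dav,SZ}
\begin{equation}\label{E|heat}
\begin{gathered}
\frac{e^{-Cd^2/t}}{CV(x,\sqrt t)}\leq H_t(x,y),\qquad
H_t(x,y)+t|\partial_tH_t(x,y)|\leq\frac{Ce^{-d^2/Ct}}{V(x,\sqrt t)},\\
|\nabla\log H_t(x,y)|\leq Ct^{-1/2}(1+d^2/t).
\end{gathered}
\end{equation}
The functions to which we apply $P_t$ have at most polynomial growth, and so do their gradients. Hence \eqref{E|heat} justifies the integrations by parts and the differentiations under the integral sign below.

The entropy and the Fisher information of the heat kernel are
\[
S_t(x):=-\int H_t(x,\cdot)\log H_t(x,\cdot)\de\Vol,\qquad
\partial_tS_t(x)=\int\frac{|\nabla H_t(x,\cdot)|^2}{H_t(x,\cdot)}\de\Vol.
\]
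By \eqref{E|heat} and the Bishop--Gromov inequality,
\begin{equation}\label{E|ent}
|S_t(x)-\log V(x,\sqrt t)|\leq C,\qquad 0\leq t\,\partial_tS_t(x)\leq C.
\end{equation}
We set
\[
\ell_t:=-\log H_t(p,\cdot),\qquad \mu_t:=H_t(p,\cdot)\Vol,
\]
\[
I(t):=\partial_tS_t(p)=\int|\nabla\ell_t|^2\de\mu_t,\qquad D(t,T):=\int S_T\de\mu_t.
\]
Given $T>0$ and $x\in M$, let $L_x:=-\log H_T(x,\cdot)$ and
\[
\Q_x(F,G):=e^{2KT}P_T(\nabla F\cdot\nabla G)(x)-\nabla P_TF(x)\cdot\nabla P_TG(x).
\]
The Bakry--\'Emery estimate \cite{BGL} says that the bilinear form $\Q_x$ is non-negative.

For fixed $x$, the quantity $P_TL_x(z)-S_T(z)$ is the relative entropy of $H_T(z,\cdot)$ with respect to $H_T(x,\cdot)$. It is non-negative and vanishes at $z=x$. Therefore
\begin{equation}\label{E|key}
(\nabla P_TL_x)(x)=\nabla S_T(x).
\end{equation}
In particular, $\Q_x(L_x,L_x)\geq0$ and \eqref{E|ent} give $|\nabla S_T|^2\leq C/T$.

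The next lemma is our form of the Blachman--Stam inequality. The term $\partial_tD$ is absent in Euclidean space, where $S_T$ is constant.

\begin{lemma}\label{L|Stam}
Let $0<T\leq t$, $Kt\leq2$, and $\lambda=\pm T/t$. Set $F_x:=(1+\lambda)\ell_{t+T}-\lambda L_x$. Then
\begin{align*}
0&\leq\int\Q_x(F_x,F_x)\de\mu_t(x)\\
&\leq I(t)-(1+\lambda)^2I(t+T)+2\lambda\,\partial_tD(t,T)+\lambda^2\partial_TD(t,T)+CK\frac Tt.
\end{align*}
\end{lemma}

\begin{proof}
Differentiating the semigroup identity in $y$ gives
\[
\int\nabla L_x(y)\,H_T(x,y)\de\mu_t(x)=\nabla\ell_{t+T}(y)\,H_{t+T}(p,y).
\]
Hence $\int P_T(\nabla\ell_{t+T}\cdot\nabla L_x)(x)\de\mu_t(x)=I(t+T)$. Expanding the square, we get
\begin{equation}\label{E|S1}
\int P_T|\nabla F_x|^2(x)\de\mu_t(x)=(1-\lambda^2)I(t+T)+\lambda^2\partial_TD.
\end{equation}
This is at most $C/t$, so multiplying it by $e^{2KT}$ increases it by at most $CKT/t$.

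For a fixed function $G$, we have $\int\nabla G\cdot\nabla\ell_s\de\mu_s=\partial_sP_sG(p)$. Consequently
\[
\int\nabla S_T\cdot\nabla\ell_t\de\mu_t=\partial_tD,\qquad
\int\nabla P_TG\cdot\nabla\ell_t\de\mu_t=\int\nabla G\cdot\nabla\ell_{t+T}\de\mu_{t+T}.
\]
We use the last identity with $G=\ell_{t+T}$, together with \eqref{E|key} and the inequality $|v|^2\geq2v\cdot\nabla\ell_t-|\nabla\ell_t|^2$. This gives
\begin{equation}\label{E|S2}
\int|\nabla P_TF_x|^2(x)\de\mu_t(x)\geq2(1+\lambda)I(t+T)-2\lambda\,\partial_tD-I(t).
\end{equation}
The lemma follows from \eqref{E|S1} and \eqref{E|S2}.
\end{proof}

Taking $\lambda=T/t$ in the definition of $F_x$, we define the \emph{deficit}
\[
\E(t,T):=\frac{t^2}{T}\int\Q_x(F_x,F_x)\de\mu_t(x)\geq0.
\]
It does not change if $g$, $t$ and $T$ are multiplied by the same constant, or if the volume measure is renormalized.

\begin{lemma}\label{L|mono}
If $0<r\leq R$ and $KR^2\leq1$, then
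\begin{equation}\label{E|mono}
\log V(p,r)+\log V(p,R)+\int_{r^2}^{R^2}\E(t,r\sqrt t)\frac{\de t}{t}\leq2D(R^2,rR)+C.
\end{equation}
If $0<T\leq t_1\leq t_2$ and $Kt_2\leq2$, then
\begin{equation}\label{E|slow}
D(t_2,T)\leq D(t_1,T)+C\log(t_2/t_1)+C.
\end{equation}
\end{lemma}

\begin{proof}
To prove \eqref{E|mono}, we rescale so that $r=1$. Set $\Lambda:=R^2$ and $J(t):=t^2I(t)$, so that $0\leq J(t)\leq Ct$. For $T=\sqrt t$ we have $T'=T/2t$. Thus Lemma \ref{L|Stam} with $\lambda=T/t$, multiplied by $t/T$, reads
\begin{equation}\label{E|diff}
\frac{\E(t,\sqrt t)}{t}+\frac{J(t+\sqrt t)-J(t)}{t^{3/2}}\leq2\frac{\mathrm d}{\mathrm dt}D(t,\sqrt t)+CK.
\end{equation}
Under the substitution $s=t+\sqrt t$,
\[
t^{-3/2}\de t=s^{-3/2}\,\frac{(1+t^{-1/2})^{3/2}}{1+\frac12t^{-1/2}}\de s=\big(s^{-3/2}+s^{-2}+O(s^{-5/2})\big)\de s.
\]
The function $J(s)s^{-5/2}\leq Cs^{-3/2}$ has bounded integral. Moreover $J(s)s^{-3/2}\leq Cs^{-1/2}$, so replacing the interval $[2,\Lambda+\sqrt\Lambda]$ by $[1,\Lambda]$ causes a bounded error. Hence
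\[
\int_1^\Lambda\frac{J(t+\sqrt t)-J(t)}{t^{3/2}}\de t=\int_1^\Lambda\frac{J(s)}{s^2}\de s+O(1)=S_\Lambda(p)-S_1(p)+O(1).
\]
By \eqref{E|ent} and Bishop--Gromov, $S_1(x)\geq S_1(p)-C(1+\sd(p,x))$, so that $D(1,1)\geq S_1(p)-C$. Integrating \eqref{E|diff} and using \eqref{E|ent}, we obtain \eqref{E|mono}.

Now fix $T$ and take $\lambda=-T/t$. Lemma \ref{L|Stam} and \eqref{E|ent} give
\[
2\,\partial_tD(t,T)\leq\frac{tI(t)-(t+T)I(t+T)}{T}+\frac Ct.
\]
The integral of the first term over $[t_1,t_2]$ is the difference of two averages of the bounded function $tI(t)$. This proves \eqref{E|slow}.
\end{proof}

The deficit controls the Hessian of $\ell_{t+T}$, but only when this is tested on gradients of functions that vary at the macroscopic scale. This restriction is what makes the estimate compatible with collapsing.

\begin{lemma}\label{L|Hess}
Assume that $K\leq1$, $Kt\leq2$ and $T\leq\min\{t,1\}$, and let $\m:=\Vol/V(p,1)$. Let $h,\varphi\in C_c^\infty(B_R(p))$ be bounded by $A$, together with their gradients and Laplacians. Then
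\[
\Big|\int\varphi\,\Big(\Hess\,\ell_{t+T}-\frac{g}{2t}\Big)(\nabla h,\nabla h)\de\m\Big|\leq C(n,t,R,A)\big(\E(t,T)+T\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
In this proof, constants depend on $n,t,R,A$. Norms, integrals and heat kernels refer to $\m$. Let $\zeta\in C_c^\infty(B_{R+2}(p))$ be a cut-off function equal to $1$ on $B_{R+1}(p)$, with $|\nabla\zeta|+|\Delta\zeta|\leq C$ \cite{CC0}. Set $f:=\zeta\ell_{t+T}$. By \eqref{E|heat}, $|f|+|\nabla f|+|\Delta f|\leq C$.

For $u\in\{f,h,\varphi\}$ and $0\leq s\leq1$, we have
\begin{equation}\label{E|basic}
\begin{gathered}
\|P_su-u\|_\infty\leq Cs,\qquad\|\nabla(P_su-u)\|_2\leq C\sqrt s,\\
\|\nabla P_su\|_\infty+\|\Hess\,P_su\|_2\leq C.
\end{gathered}
\end{equation}
The first two bounds follow from the bound on $\Delta u$. The last one follows from the Bakry--\'Emery estimate and the integrated Bochner formula. We will also use that $\|\nabla P_sw\|_2\leq\|\nabla w\|_2$ and $\|P_sw-w\|_2\leq\sqrt s\,\|\nabla w\|_2$ for $w\in W^{1,2}$.

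\smallskip
\textbf{Step 1.} We estimate two covariances. Recall that
\[
\Cov(h,w):=P_T(hw)-P_Th\,P_Tw=2\int_0^TP_s(\nabla P_{T-s}h\cdot\nabla P_{T-s}w)\de s.
\]
For $v:=\Cov(h,h)$, this formula and \eqref{E|basic} give
\begin{equation}\label{E|var}
0\leq v\leq CT,\qquad\|\nabla v\|_2\leq CT,\qquad\big\|v/T-2|\nabla h|^2\big\|_2\leq C\sqrt T.
\end{equation}
We replace $P_Tf$ by $f$ using \eqref{E|basic}, and integrate by parts against the bounded function $\mathrm{div}(\varphi\nabla f)$. We find
\begin{equation}\label{E|cov1}
\frac1T\int\varphi\,\nabla P_Tf\cdot\nabla v=2\int\varphi\,\nabla f\cdot\nabla|\nabla h|^2+O(\sqrt T).
\end{equation}
Next let $w:=\nabla f\cdot\nabla h$, so that $\|\nabla w\|_2\leq C$. In the same way, for $0\leq s\leq T$,
\begin{align*}
\int P_s\varphi\;\nabla P_{T-s}h\cdot\nabla P_{T-s}w&=-\int\mathrm{div}(\varphi\nabla h)\,P_{T-s}w+O(\sqrt T)\\
&=\int\varphi\,\nabla h\cdot\nabla w+O(\sqrt T).
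\end{align*}
Therefore
\begin{equation}\label{E|cov2}
\frac1T\int\varphi\,\Cov(h,w)=2\int\varphi\,\nabla h\cdot\nabla w+O(\sqrt T).
\end{equation}

\smallskip
\textbf{Step 2.} We test $\Q_x$ against $q_x:=(h-P_Th(x))^2$. Since $P_Tq_x=v+(P_Th-P_Th(x))^2$, we have $(\nabla P_Tq_x)(x)=\nabla v(x)$. Moreover,
\begin{equation}\label{E|qq}
\Q_x(q_x,q_x)\leq C\,P_T|\nabla q_x|^2(x)\leq Cv(x)\leq CT.
\end{equation}
By definition,
\[
\Q_x(f,q_x)=2e^{2KT}\Cov(h,w)(x)-\nabla P_Tf(x)\cdot\nabla v(x).
\]
The function $G:=\ell_{t+T}-f$ vanishes on $B_{R+1}(p)$. So \eqref{E|heat} gives $\Q_x(G,G)\leq CT^2$ for $x\in B_R(p)$, and then $|\Q_x(G,q_x)|\leq CT^{3/2}$. Since
\[
\Hess f(\nabla h,\nabla h)=\nabla h\cdot\nabla w-\tfrac12\nabla f\cdot\nabla|\nabla h|^2,
\]
equations \eqref{E|cov1} and \eqref{E|cov2} yield
\begin{equation}\label{E|Q1}
\frac1T\int\varphi(x)\,\Q_x(\ell_{t+T},q_x)\de\m(x)=4\int\varphi\,\Hess\,\ell_{t+T}(\nabla h,\nabla h)+O(\sqrt T).
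\end{equation}

On the other hand, integration by parts and \eqref{E|key} give
\[
\Q_x(L_x,q_x)=e^{2KT}P_T(\Delta q_x)(x)-\nabla S_T(x)\cdot\nabla v(x).
\]
Here $\Delta q_x=2|\nabla h|^2+2(h-P_Th(x))\Delta h$, and the second summand contributes at most $C\sqrt{v(x)}\leq C\sqrt T$. Also $\|\nabla S_T\cdot\nabla v\|_2\leq C\sqrt T$, by \eqref{E|var} and the bound $|\nabla S_T|^2\leq C/T$. Thus
\begin{equation}\label{E|Q2}
\int\varphi(x)\,\Q_x(L_x,q_x)\de\m(x)=2\int\varphi|\nabla h|^2+O(\sqrt T).
\end{equation}
The right hand side of \eqref{E|Q1} is bounded. Combining \eqref{E|Q1} and \eqref{E|Q2}, we get
\[
\frac1T\int\varphi(x)\,\Q_x(F_x,q_x)\de\m(x)=4\int\varphi\Big(\Hess\,\ell_{t+T}-\frac g{2t}\Big)(\nabla h,\nabla h)+O(\sqrt T).
\]
Finally, $\m\leq C\mu_t$ on $B_R(p)$. By the Cauchy--Schwarz inequality and \eqref{E|qq}, the left hand side is at most $C\E(t,T)^{1/2}$ in absolute value.
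\end{proof}

We now pass to limit spaces. Let $(M_i,g_i,p_i)\to(\X,\sd,\m,o)$, with $\Ric\geq-K_i$ and $K_i\to K$. We use the following known facts.
\begin{itemize}
\item[(F1)] $\X$ is an $\RCD(-K,n)$ space. The renormalized heat kernels converge locally uniformly \cite{AHT}, and \eqref{E|heat} holds on $\X$. If $K=0$, then $\Delta\ell_t\leq n/2t$ \cite{Jia}, and $4t\ell_t\to\sd(o,\cdot)^2$ as $t\to0$, by the sharp Gaussian bounds of \cite{JLZ}.
\item[(F2)] Call a sequence $h_i\in C_c^\infty(B_R(p_i))$ \emph{admissible} if it converges uniformly and $|h_i|+|\nabla h_i|+|\Delta h_i|$ is uniformly bounded. If $f_i\to f$ and $h_i\to h$ are admissible, then $\Delta h_i\to\Delta h$ weakly in $L^2$, and $\nabla f_i\cdot\nabla h_i\to\nabla f\cdot\nabla h$ strongly in $L^2$ \cite{AH}.
\item[(F3)] Locally Lipschitz functions on $\X$ with locally bounded Laplacian have a Hessian in $L^2_{loc}$. They satisfy $\mathrm d(\nabla f\cdot\nabla h)=\Hess f(\nabla h,\cdot)+\Hess\,h(\nabla f,\cdot)$ \cite{Gig}.
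\item[(F4)] If $j$ is the essential dimension, then $\lim_{r\to0}r^{-j}\m(B_r(x))$ exists in $(0,\infty)$ for almost every $x$ \cite{CC,CN,AHT}. If $\X$ is $\RCD(0,N)$, then $j\leq N$ \cite{MN}, and equality implies that $\X$ is non-collapsed \cite{BGHZ}.
\end{itemize}

\begin{lemma}\label{L|cone}
In this setting, assume that $K_i\to0$ and that $\X$ is not a point. Assume also that, for some positive $c_i\to0$, the deficits of $(M_i,g_i,p_i)$ satisfy
\[
\int_{1/L}^L\E_i(t,c_i\sqrt t)\frac{\de t}t\to0\qquad\text{for every }L>1.
\]
Then there is $\kappa\geq1$ such that $\X$ is an $\RCD(0,\kappa)$ metric cone with vertex $o$, and
\begin{equation}\label{E|Gauss}
\m(B_r(o))=r^\kappa,\qquad H_t(o,\cdot)=\frac{e^{-\sd(o,\cdot)^2/4t}}{\Gamma(1+\kappa/2)(4t)^{\kappa/2}}.
\end{equation}
If in addition $\m(B_r(x))\leq Ar^k$ for all $x\in\X$ and $r>0$, then $\kappa=k$ is an integer and $\X$ is a non-collapsed $\RCD(0,k)$ space.
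\end{lemma}

\begin{proof}
Along a subsequence, $\E_i(t,c_i\sqrt t)\to0$ for all $t$ in a set $\mathcal T\subset(0,\infty)$ of full measure. We denote by $g$ the scalar product on the tangent module of $\X$.

\smallskip
\textbf{Step 1.} We show that $\Hess\,\ell_t=g/2t$ on $\X$ for $t\in\mathcal T$.

The identity
\[
\int\varphi\,\Hess f(\nabla h,\nabla h)=\int\Big(\tfrac12|\nabla h|^2\,\mathrm{div}(\varphi\nabla f)-(\nabla f\cdot\nabla h)\,\mathrm{div}(\varphi\nabla h)\Big)
\]
holds on $M_i$ and, by (F3), on $\X$. By (F2), its right hand side passes to the limit along admissible sequences. We take for $f_i$ a cut-off of $\ell_{t+c_i\sqrt t}$ on $M_i$. Lemma \ref{L|Hess} then gives
\[
\int\varphi\,\Big(\Hess\,\ell_t-\frac g{2t}\Big)(\nabla h,\nabla h)\de\m=0
\]
whenever $h$ and $\varphi$ are subsequential limits of admissible sequences.

Let $u$ be a compactly supported Lipschitz function on $\X$, and let $s>0$. On any given ball, $P_su$ agrees with such a limit. To see this, approximate $u$ by uniformly Lipschitz functions on $M_i$, apply $P_s$, and multiply by the cut-off functions of \cite{CC0}. As $s\to0$, $P_su\to u$ uniformly and in $W^{1,2}$. Varying $\varphi$ first and then $h$, we conclude that $\Hess\,\ell_t(\nabla u,\nabla u)=|\nabla u|^2/2t$ almost everywhere. These gradients generate the tangent module, so the claim follows by polarization.

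\smallskip
\textbf{Step 2.} We show that $w:=t\ell_t-s\ell_s$ is constant for $s<t$ in $\mathcal T$.

For $\tau\in\mathcal T$, Step 1 and (F3) show that $\ell_\tau-\tau|\nabla\ell_\tau|^2$ has zero differential. It is therefore a constant, and this constant is at most $\inf\ell_\tau\leq\ell_\tau(o)$. By the heat equation and (F1),
\[
\partial_\tau(\tau\ell_\tau)=\ell_\tau-\tau|\nabla\ell_\tau|^2+\tau\Delta\ell_\tau\leq\ell_\tau(o)+\frac n2.
\]
Integrating over $[s,t]$, we see that $w$ is bounded above. Moreover $\Hess\,w=0$, so $|\nabla w|$ is a constant $\alpha$.

Suppose that $\alpha>0$. The function $u:=w-\frac\alpha2\sd(o,\cdot)$ has compact superlevel sets. For $\delta\in(0,1)$, let $\eta:=(u-\max u+\delta)_+$. Since $\Delta w$ is locally bounded, there is $C'$ independent of $\delta$ such that
\[
\frac{\alpha^2}2\,\m(\{\eta>0\})\leq\int\nabla\eta\cdot\nabla w\de\m=-\int\eta\,\Delta w\de\m\leq C'\delta\,\m(\{\eta>0\}).
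\]
This is impossible for small $\delta$. Hence $\alpha=0$.

\smallskip
\textbf{Step 3.} We prove \eqref{E|Gauss}.

Set $f:=\sd(o,\cdot)^2/2$. Letting $s\to0$ in Step 2 and using (F1), we get $\ell_t=f/2t+\ell_t(o)$ for $t\in\mathcal T$. By continuity this holds for every $t>0$. Since $|\nabla f|^2=2f$, the heat equation becomes $\Delta f=2t\,\partial_t\ell_t(o)$. Both sides must be equal to a constant $\kappa$, and so
\begin{equation}\label{E|f}
\Hess f=g,\qquad\Delta f=\kappa,\qquad H_t(o,\cdot)=c\,t^{-\kappa/2}e^{-f/2t}.
\end{equation}
Thus $\int e^{-f/2t}\de\m=t^{\kappa/2}/c$ for all $t$, and $\kappa>0$ because $\X$ is not a point. Uniqueness of the Laplace transform and the normalization $\m(B_1(o))=1$ give \eqref{E|Gauss}. In particular $\X$ is non-compact, so its volume grows at least linearly and $\kappa\geq1$.

\smallskip
\textbf{Step 4.} We show that $\X$ is $\RCD(0,\kappa)$.

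Recall that a test function is a bounded Lipschitz function in the domain of the Laplacian, whose Laplacian is in $W^{1,2}$. On each ball, $f$ agrees with a test function. Let $\varphi\geq0$ be a compactly supported test function with bounded Laplacian. Since $\X$ is $\RCD(0,n)$, the bilinear form
\[
\Gamma_2(u,v;\varphi):=\frac12\int\big((\nabla u\cdot\nabla v)\Delta\varphi-\varphi\,\nabla u\cdot\nabla\Delta v-\varphi\,\nabla v\cdot\nabla\Delta u\big)\de\m
\]
is non-negative. By \eqref{E|f}, $\Gamma_2(f,f;\varphi)=\int f\Delta\varphi=\kappa\int\varphi$. For a test function $h$, the equation $\Hess f=g$ gives
\[
2\,\nabla h\cdot\nabla\varphi=\nabla(\nabla f\cdot\nabla h)\cdot\nabla\varphi+\nabla(\nabla f\cdot\nabla\varphi)\cdot\nabla h-\nabla f\cdot\nabla(\nabla h\cdot\nabla\varphi).
\]
We integrate this by parts, using $\Delta f=\kappa$:
\[
-2\int\varphi\Delta h=-\int(\nabla f\cdot\nabla h)\Delta\varphi+\int\varphi\,(\kappa\Delta h+\nabla f\cdot\nabla\Delta h)-\kappa\int\varphi\Delta h.
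\]
In other words, $\Gamma_2(f,h;\varphi)=\int\varphi\Delta h$. For every $c\in\R$, the inequality $\Gamma_2(h-cf,h-cf;\varphi)\geq0$ now reads
\[
\Gamma_2(h,h;\varphi)\geq\int\varphi\,(2c\Delta h-\kappa c^2)\de\m.
\]
The functional $\Gamma_2(h,h;\cdot)$ is a non-negative Radon measure \cite{Sav}. Taking the supremum over rational $c$, we find that it dominates $\kappa^{-1}(\Delta h)^2\m$. By \cite{EKS,AMS}, $\X$ is $\RCD(0,\kappa)$.

\smallskip
\textbf{Step 5.} Conclusion.

An $\RCD(0,\kappa)$ space in which $r^{-\kappa}\m(B_r(o))$ is constant is a metric cone with vertex $o$ \cite{DPG}. Assume now the additional volume bound. Then $r^\kappa\leq Ar^k$ for all $r>0$, so $\kappa=k$. By (F4), the essential dimension is at least $k$ because of the volume bound, and at most $k$ because of Step 4. Hence it equals $k$, and $\X$ is non-collapsed.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2}, and \ref{T3}}

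\begin{proof}[Proof of Theorem \ref{T3}]
Discard the non-negative integral in \eqref{E|mono}, and apply \eqref{E|ent} to $S_{rR}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Here constants may depend on $M$ and $p$. By \eqref{E|hyp} and \eqref{E|ent}, we have $2D(R^2,R)\leq k\log R+C$ for $R\geq1$. Along some sequence $R\to\infty$, we also have $\log V(p,R)\geq k\log R-C$. Hence \eqref{E|mono} with $r=1$ gives
\[
\int_1^\infty\E(t,\sqrt t)\frac{\de t}t<\infty.
\]
Let $(M,r_i^{-2}g,p)$ converge to an asymptotic cone $\X$. Since $M$ is non-compact, $\X$ is not a point. The deficits of the rescaled metrics satisfy
\[
\int_{1/L}^L\E_i(t,r_i^{-1}\sqrt t)\frac{\de t}t=\int_{r_i^2/L}^{Lr_i^2}\E(t,\sqrt t)\frac{\de t}t\to0.
\]
By Lemma \ref{L|cone}, $\X$ is a metric cone.

If $\inf_ir_i^{-k}V(p,r_i)>0$, the upper bound in \eqref{E|hyp} gives $\m(B_r(x))\leq Cr^k$ for all $x\in\X$ and $r>0$, and the last assertion of Lemma \ref{L|cone} applies. Such a sequence $r_i$ exists, so $k$ is an integer.
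\end{proof}

In Theorem \ref{T2} the upper volume bound is part of the conclusion. We obtain it by iterating the comparison between three radii.

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $p\in\X$. After rescaling and changing base points, we may assume that $(\X,p)$ is the limit of $(M_i,g_i,p_i)$ with $\Ric\geq-1$. Constants may now depend on $\X$ and $p$. Define $S_T$ on $\X$ using the measure $\m$, and set
\[
N_T(x):=S_T(x)-\frac k2\log T=\log\frac{\m(B_{\sqrt T}(x))}{T^{k/2}}+O(1),\qquad a(x):=1+\sd(p,x).
\]
By (F1) and \eqref{E|ent}, Theorem \ref{T3} and \eqref{E|slow} pass to the limit. We apply the former with centre $x$ and radii $T$ and $1$, and use that $\log\m(B_1(x))\geq-Ca(x)$. We obtain
\begin{align}
N_{T^2}&\leq2P_1N_T+Ca&&\text{for }T\leq1,\label{E|A}\\
P_2N_T(p)&\leq P_\tau N_T(p)+C(\tau)&&\text{for }T\leq\tau\leq1.\label{E|B}
\end{align}

\smallskip
\textbf{Step 1.} We show that $P_{1/2}N_T\geq-Ca$ for $T\leq1/2$.

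This is the entropy estimate of \cite{Bam,Ge}, with the essential dimension in place of $n$. The reverse Poincar\'e inequality \cite{BGL}, valid on $\RCD(-1,n)$ spaces, gives
\[
|\nabla P_su|^2\leq\Big(\frac1{2s}+1\Big)P_s(u^2).
\]
We apply it to a countable dense family of functions $u\in C_c(\X)$. By duality in $L^2(H_s(x,\cdot)\m)$, for almost every $x$ and every unit tangent vector $e$ at $x$,
\[
\int\frac{(\nabla_xH_s(x,y)\cdot e)^2}{H_s(x,y)}\de\m(y)\leq\frac1{2s}+1.
\]
The tangent module has dimension $k$. Summing over an orthonormal basis gives
\[
\Phi_s(x):=\int\frac{|\nabla_xH_s(x,y)|^2}{H_s(x,y)}\de\m(y)\leq\frac k{2s}+k.
\]
Now apply the identity
\[
P_\sigma(u\log u)-P_\sigma u\log P_\sigma u=\int_0^\sigma P_{\sigma-s}\Big(\frac{|\nabla P_su|^2}{P_su}\Big)\de s
\]
to $u=H_T(\cdot,y)$ with $\sigma=1/2$, and integrate in $y$. With $t=T+1/2$, this yields
\[
S_t-P_{1/2}S_T=\int_T^tP_{t-s}\Phi_s\de s\leq\frac k2\log\frac tT+k.
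\]
Hence $P_{1/2}N_T\geq N_t-k\geq-Ca$.

\smallskip
\textbf{Step 2.} We prove the upper volume bound.

By Step 1, we can choose $C_0$ such that $w_T:=P_{1/2}N_T+C_0a\geq1$ for all $T\leq1/2$. Set
\[
\beta(T):=P_{3/2}w_T(p)=P_2N_T(p)+O(1).
\]
Then $\beta\geq1$, and $\beta$ is locally bounded on $(0,1/2]$. The Li--Yau Harnack inequality \cite{LY} passes to $\X$ and gives
\begin{equation}\label{E|C}
P_1N_T\leq P_{1/2}w_T\leq Ce^{Ca^2}\beta(T).
\end{equation}
By \eqref{E|A}, there is $C_1$ such that $N_{T^2}\leq C_1e^{C_1a^2}\beta(T)$.

Fix $\tau\leq1/2$ so small that $e^{C_1a^2}$ is integrable with respect to $\mu_\tau=H_\tau(p,\cdot)\m$. By (F4), the sets $E_\Lambda:=\{\sup_{T\leq1}N_T>\Lambda\}$ decrease to a null set as $\Lambda\to\infty$. So we can fix $\Lambda>0$ with
\[
C_1\int_{E_\Lambda}e^{C_1a^2}\de\mu_\tau\leq\frac12.
\]
For $T\leq\tau$, inequality \eqref{E|B} then gives
\[
\beta(T^2)\leq\int N_{T^2}\de\mu_\tau+C\leq\frac12\beta(T)+\Lambda+C.
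\]
Since $\beta$ is bounded on $[\tau^2,\tau]$, iteration shows that it is bounded on $(0,\tau]$. Thus $N_T\leq Ce^{C_1a^2}$ for $T\leq\tau^2$, which proves the first assertion. By \eqref{E|C}, we also have
\begin{equation}\label{E|D}
P_1N_T(p)\leq C\qquad\text{for }T\leq\tau.
\end{equation}

\smallskip
\textbf{Step 3.} We study the tangent cones at $p$.

Let $s_j\to0$ satisfy $\m(B_{s_j}(p))\geq cs_j^k$ with $c>0$. By \eqref{E|D},
\[
2P_1S_{s_j}(p)-\log\m(B_{s_j}(p))\leq C.
\]
For each $j$, apply \eqref{E|mono} on $M_i$ with $r=s_j$ and $R=1$, where $i=i(j)\geq j$ is large enough. It follows that the measures
\[
\nu_j:=1_{[s_j^2,1]}(t)\,\E_{i(j)}(t,s_j\sqrt t)\frac{\de t}t
\]
have uniformly bounded mass. Along a subsequence, they converge vaguely to a finite measure $\nu$ on $(0,1]$.

Let $\mathsf Y$ be a tangent cone at $p$, obtained along $r_l\to0$. The intervals $J_l:=[r_l^3,r_l]$ satisfy $\nu(J_l)\to0$. Choose $j=j(l)$ so large that $\nu_j(J_l)\leq\nu(J_l)+1/l$, that $s_j\leq r_l^2$, and that the manifolds $(M_{i(j)},r_l^{-2}g_{i(j)},p_{i(j)})$ converge to $\mathsf Y$ as $l\to\infty$. After rescaling, $J_l$ becomes $[r_l,1/r_l]$. Hence these manifolds satisfy the assumptions of Lemma \ref{L|cone} with $c_l=s_{j(l)}/r_l$, and $\mathsf Y$ is a metric cone.

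If $\inf_lr_l^{-k}\m(B_{r_l}(p))>0$, then by Step 2 every ball of radius $r$ in $\mathsf Y$ has measure at most $Cr^k$. The last assertion of Lemma \ref{L|cone} completes the proof.
\end{proof}

\section{Applications}

Corollary \ref{C1} follows from Theorem \ref{T1} and the next result. Its upper bound rests on the descent through scales of Kapovitch--Wilking \cite{KW}, in the form used by Antonelli \cite{Ant} to prove \eqref{E|Gromov}.

\begin{thm}\label{T4}
Let $(M^n,g)$ be non-compact, with $\Ric\geq0$ and $\inf_xV(x,1)>0$. Then there is an integer $k\geq1$ such that $\sup_xV(x,r)\asymp r^k$ for $r\geq1$.
\end{thm}

\begin{proof}
In this proof, a \emph{blow-down} is any limit of $(M,r_i^{-2}g,x_i)$ with $r_i\to\infty$ and arbitrary base points $x_i$. A tangent cone of a blow-down is again a blow-down. Let $k\geq1$ be the largest integer such that some blow-down splits as $\R^k\times Y$. For any such splitting, $Y$ is a point. Otherwise, the tangent cone at an interior point of a geodesic of $Y$ would split off $\R^{k+1}$. In particular, $\R^k$ is a blow-down, and every blow-down has essential dimension at most $k$.

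\smallskip
\textbf{Step 1.} If $(M,r_i^{-2}g,x_i)\to\R^k$ with $r_i\to\infty$, then $r_i^{-k}V(x_i,r_i)$ is bounded.

By \cite{CC0,CC}, there are harmonic maps $u_i:B_{4r_i}(x_i)\to\R^k$ with $|\nabla u_i|\leq C$ such that $u_i/r_i$ is a Gromov--Hausdorff approximation for $r_i^{-2}g$, with error tending to zero. Moreover, the average of
\[
e_i:=\sum_{a,b}|\nabla u_i^a\cdot\nabla u_i^b-\delta_{ab}|+r_i^2|\Hess\,u_i|^2
\]
is at most $\delta_i^2$, for some positive $\delta_i\to0$. Let $G_i$ be the set of $y\in B_{r_i}(x_i)$ such that the average of $e_i$ on $B_s(y)$ is at most $\delta_i$ for all $s\leq r_i$. By the maximal inequality, $\Vol(G_i)\geq V(x_i,r_i)/2$ for large $i$.

If $y_i\in G_i$ and $s_i=o(r_i)$, then every limit of $(M,s_i^{-2}g,y_i)$ splits as $\R^k\times Y$, and $(u_i-u_i(y_i))/s_i$ subconverges to the projection onto $\R^k$ \cite[Lemma 2.1]{KW}.

We claim that there is $L$ such that, for large $i$,
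\[
y,z\in G_i,\quad|u_i(y)-u_i(z)|\leq1\quad\Longrightarrow\quad\sd(y,z)\leq L.
\]
If not, along a subsequence there are such pairs with $s_i:=\sd(y_i,z_i)\to\infty$. The approximation property gives $s_i=o(r_i)$. We then obtain a blow-down $\R^k\times Y$ containing two points at distance $1$ with the same projection. This contradicts the fact that $Y$ is a point.

The image $u_i(G_i)$ is covered by $Cr_i^k$ sets of diameter $1$. By the claim, $G_i$ is covered by $Cr_i^k$ closed balls of radius $L$, each of volume at most $\omega_nL^n$. This proves Step 1.

\smallskip
\textbf{Step 2.} We prove the upper bound.

Suppose that it fails. Almost maximizing $r^{-k}V(x,r)$ over $x\in M$ and $1\leq r\leq i$, we find $x_i$ and $r_i$ such that $\theta_i:=r_i^{-k}V(x_i,r_i)\to\infty$ and
\[
V(x,r)\leq2\theta_ir^k\qquad\text{for all }x\in M,\ 1\leq r\leq r_i.
\]
By Bishop's inequality, $r_i\to\infty$. A corresponding blow-down satisfies $\m(B_r(x))\leq2r^k$ for all $x$ and $r\leq1$. By (F4), its essential dimension is at least $k$, hence equal to $k$. It therefore has a point with tangent cone $\R^k$ and positive $k$-density. A diagonal argument gives $c>0$, points $y_i$ and radii $\rho_i\to\infty$ such that $(M,\rho_i^{-2}g,y_i)\to\R^k$ and $V(y_i,\rho_i)\geq c\theta_i\rho_i^k$. This contradicts Step 1.

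\smallskip
\textbf{Step 3.} We prove the lower bound.

In Step 1, take $y_i\in G_i$ and $s_i=1$. A subsequence of $(M,g,y_i)$ converges to $\R^k\times Y$ without collapsing. By volume convergence \cite{CC}, there is $c>0$ such that $\lim_iV(y_i,r)\geq cr^k$ for every $r\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The assumption implies that $\inf_xV(x,1)>0$ and that $V(y,r)\geq A^{-1}\sup_xV(x,r)$ for all $y$ and $r\geq1$. Now apply Theorems \ref{T4} and \ref{T1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Sormani \cite{Sor2} proved that, if $\Ric\geq0$ and $\pi_1(M)$ is not finitely generated, then the base point of some asymptotic cone is not a pole. The vertex of a metric cone is a pole, so the first assertion follows from Theorem \ref{T1}.

Under the additional assumption, every asymptotic cone satisfies \eqref{E|Gauss} with $\kappa=k$. The two limits follow from the convergence of the renormalized measures and heat kernels, since $\omega_k=\pi^{k/2}/\Gamma(1+k/2)$.
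\end{proof}

The next proof is the only place where \eqref{E|Gromov} is used.

\begin{proof}[Proof of Corollary \ref{C3}]
Item (1) follows from \eqref{E|Gromov} and Theorem \ref{T1}.

For item (2), let $(\tilde M,\tilde p)$ be the universal covering, and set
\[
\Gamma(R):=\{\gamma\in\pi_1(M):\sd(\tilde p,\gamma\tilde p)\leq R\}.
\]
Words in $b$ elements which are independent in $H_1(M;\mathbb Q)$ show that $\#\Gamma(R)\geq cR^b$ for $R\geq1$. As in \cite{And}, translating a Dirichlet domain gives
\[
\#\Gamma(R)\cdot V(p,R)\leq\Vol(B_{2R}(\tilde p))\leq CR^{n-2},
\]
where the last inequality is \eqref{E|Gromov} on $\tilde M$. With the growth assumption, we deduce that
\[
\#\Gamma(R)\asymp R^b,\qquad\Vol(B_R(\tilde p))\asymp R^{n-2}.
\]
By Theorem \ref{T1}, every asymptotic cone $(\X,o)$ of $\tilde M$ is a non-collapsed $\RCD(0,n-2)$ metric cone.

Let $r_i$ be the radii defining $\X$. Write $\X=\R^m\times Y$, where $Y$ is a metric cone with vertex $y$ which contains no lines. Isometries of $\X$ preserve this splitting. Isometries of $Y$ fix $y$, since a cone with two vertices contains a line. Every limit of points in the orbit of $\tilde p$ is the image of $o$ under an isometry of $\X$, and therefore lies in $\R^m\times\{y\}$.

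For $\varepsilon\in(0,1)$ and large $i$, a maximal $\varepsilon r_i$-separated subset of $\Gamma(r_i)\tilde p$ has at least
\[
\frac{\#\Gamma(r_i)}{\#\Gamma(\varepsilon r_i)}\geq c\varepsilon^{-b}
\]
points, with $c$ independent of $\varepsilon$. Thus the closed unit ball of $\R^m$ contains at least $c\varepsilon^{-b}$ points which are $\varepsilon$-separated. Letting $\varepsilon\to0$ gives $m\geq b$.
\end{proof}

\section{Conclusive remarks}\label{S5}

We finish with the two examples announced in the Introduction.

\begin{remark}[The volume ratio need not converge]
Let $k\geq3$. On $\R^k\times S^2$ consider the metric $\mathrm dr^2+h(r)^2g_{S^{k-1}}+f(r)^2g_{S^2}$. Let $\chi:\R\to[-1,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to the sine function on $[2,\infty)$. For $s:=\log r\geq s_0$, set $h=re^{\alpha(s)}$ and $f=e^{\phi(s)}$, where
\[
\phi(s):=\chi(\log(s/s_0)),\qquad(k-1)\alpha(s):=2\phi(s)+s^{-1/2}-4.
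\]
The first derivatives of $\alpha$ and $\phi$ are $O(s^{-1})$ and the second derivatives are $O(s^{-2})$, uniformly in $s_0\geq1$. In the radial direction,
\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=-(k-1)(\alpha''+\alpha'+\alpha'^2)-2(\phi''-\phi'+\phi'^2)\\
&=\tfrac12s^{-3/2}+O(s^{-2}).
\end{align*}
The eigenvalues of $\Ric$ along $S^{k-1}$ and $S^2$ are respectively
\[
r^{-2}\big((k-2)(e^{-2\alpha}-1)+O(s^{-1})\big)\qquad\text{and}\qquad e^{-2\phi}+O(r^{-2}).
\]
All three are positive if $s_0$ is large.

Near $r=e^{s_0}$ we have $f=1$, $h''<0$ and $0<h'<h/r<1$. So we can extend $f$ by $1$, and $h$ to a smooth concave function equal to $r$ near $0$. The resulting metric has $\Ric\geq0$ and uniformly positive scalar curvature, and it is bi-Lipschitz to the standard product. However,
\[
\frac{V(p,r)}{r^k}=(4\pi\omega_k+o(1))\,e^{4\phi(\log r)-4}
\]
has no limit. The asymptotic cones are cones over round spheres whose radii fill an interval.
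\end{remark}

\begin{remark}[The splitting in Corollary \ref{C3} takes place only at infinity]
Let $b\geq1$. The function $u:=(1+|x|^2)^{-1/4}$ on $\R^3$ satisfies
\[
-\Delta u\geq\tfrac14(1+|x|^2)^{-5/4}\geq|\nabla u|^2.
\]
On $M:=\R^3\times T^b\times S^2$ consider the metric
\[
e^{2b\varepsilon u}g_{\R^3}+e^{2\varepsilon u}g_{T^b}+e^{-2b\varepsilon u}g_{S^2}.
\]
By the warped product formulas, the Ricci tensor along $\R^3$ is
\[
-b\varepsilon\,\Delta u\;g_{\R^3}-(3b^2+b)\varepsilon^2\,\mathrm du\otimes\mathrm du.
\]
Its eigenvalues along $T^b$ and $S^2$ are $-\varepsilon e^{-2b\varepsilon u}\Delta u$ and $e^{2b\varepsilon u}+b\varepsilon e^{-2b\varepsilon u}\Delta u$. For small $\varepsilon>0$, we get $\Ric>0$ and $\Scal\geq1$. Here $n=b+5$, $b_1(M)=b$ and $V(p,r)\asymp r^3=r^{n-2-b}$. Thus Corollary \ref{C3} applies, while the universal covering contains no line. Replacing $S^2$ by $S^m$ changes the growth condition, so for $n>b+5$ we take instead the product of $M$ with $\R^{n-b-5}$. In that case the covering acquires no Euclidean factor beyond the one already present in the quotient.
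\end{remark}

\end{document}
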